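\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A quadratic query lower bound at the algorithmic threshold\\ of mean-field spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simulated annealing and gradient methods are the usual tools for optimising the Hamiltonian of a mixed $p$-spin glass on $n$ sites. They are expected to stall at or below an explicit energy $\ALG$. Existing proofs require the output to be a stable function of the disorder, and do not reach time scales polynomial in $n$. As in approximate simulation, we use the device of freezing the potentials over short steps, so that the sites can be treated one at a time. With it we show that any algorithm needs order $n^2$ adaptive linear measurements of the disorder to exceed $\ALG+\epsilon$ with more than exponentially small probability. Neither stability nor a limit on computation is assumed. In particular, Glauber dynamics under any annealing schedule needs order $n$ sweeps to pass this level, and any gradient method needs order $n$ gradients. The bounds are explicit and hold for both Ising and spherical spins.
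\end{abstract}

\section{Introduction}

Mean-field spin glasses are random polynomials on the cube $\{-1,1\}^n$ or on the sphere. The Sherrington--Kirkpatrick model and the pure $p$-spin models are the best known examples. Their maximum is described by the Parisi formula \cite{AC17}, but the value that can be reached by an efficient algorithm may be strictly smaller. Following Subag \cite{Subag} and Montanari \cite{Mon19}, El Alaoui, Montanari and Sellke \cite{AMS} identified an energy $\ALG$ as the natural limit of a family of message passing algorithms. It is widely expected that no efficient method can do better.

The main evidence is the theorem of Huang and Sellke \cite{HS}, proved there for even mixtures, that $\ALG$ cannot be exceeded by an algorithm whose output is an $\bigO(1)$-Lipschitz function of the disorder. This covers gradient descent, message passing and Langevin dynamics over times that do not grow with $n$. Two difficulties arise if one wishes to go further. First, the available Lipschitz constants grow exponentially in time, so nothing is learnt about a method that runs for $n^{0.01}$ iterations. Second, single-site dynamics such as simulated annealing make discontinuous decisions, so their usual construction is not Lipschitz even over one sweep. We are not aware of any bound at the level $\ALG$, for any of these methods, over times polynomial in $n$.

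In this paper we prove such a bound for all of them at once. We show that $\ALG$ cannot be exceeded using $o(n^2)$ linear measurements of the disorder, however they are chosen and processed. The idea resembles that of McVinish and Hodgkinson \cite{MH}, who simulate a long-range spin system by holding its potentials fixed between sampling epochs, so that each site becomes a one-dimensional process run on its own clock. We apply an analogous approximation to the conditional mean of the output of an algorithm, with one epoch for each measurement. As in \cite{MH}, the errors are bounded explicitly for finite $n$.

\subsection{The basic model}

Let $\Sigma_n$ denote either $\{-1,1\}^n$ (the \emph{Ising} case) or $\{\sigma\in\R^n:|\sigma|^2=n\}$ (the \emph{spherical} case). Fix a field $h\in\R$ and coefficients $c_2,\dots,c_P\ge0$, not all zero, and put $\xi(q)=\sum_{p=2}^Pc_p^2q^p$. The \emph{disorder} $G=(G^{(2)},\dots,G^{(P)})$ consists of tensors $G^{(p)}\in(\R^n)^{\otimes p}$ with independent standard normal entries, and the Hamiltonian is
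\[
H(\sigma)=h\sum_{i=1}^n\sigma_i+\sum_{p=2}^P\frac{c_p}{n^{(p-1)/2}}\ip{G^{(p)}}{\sigma^{\otimes p}}.
\]
It is convenient to write $x=\sigma/\sqrt n$, which is a unit vector, and to define $\Phi(x)=(c_px^{\otimes p})_{p=2}^P$. Then
\begin{equation}\label{eq:H}
H(\sigma)=h\sum_{i=1}^n\sigma_i+\sqrt n\,\ip{G}{\Phi(x)},\qquad \ip{\Phi(x)}{\Phi(y)}=\xi(x\cdot y).
\end{equation}
The error bounds will be expressed through the constant $K>0$ given by
\begin{equation}\label{eq:K}
K^2\coloneqq\sum_{p=2}^Pc_p^2\,p^2(p-1)^2=2\xi''(1)+4\xi'''(1)+\xi''''(1).
\end{equation}
Each of $4\xi(1)$, $\xi'(1)$ and $\xi''(1)$ is at most $K^2$.

\subsection{Query algorithms}

A \emph{query} is a vector $a$ in the same Euclidean space as $G$, and its \emph{answer} is the exact value of $\ip{G}{a}$. An \emph{algorithm with $M$ queries} chooses each query as a measurable function of the earlier answers and of a random seed independent of $G$. After $M$ queries it returns a point $\sigma\in\Sigma_n$ in the same manner. It knows $\xi$ and $h$, and its computation is free.

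One query is enough to evaluate $H$ at a point, to evaluate one partial derivative of any order, or to find the change in energy caused by flipping a spin. A gradient or a Hessian--vector product costs $n$ queries, as does a sweep of Glauber dynamics. A step of the Euler scheme of \cite{MH} costs $n$ queries, and a step of the midpoint scheme costs $2n$.

We say that an algorithm is in \emph{standard form} if it is deterministic, its queries $a_1,\dots,a_M$ are orthonormal, and their span contains $\Phi(x)$. Any algorithm can be brought to this form at the price of one more query (see Appendix \ref{app:main}). The answers $g_1,\dots,g_M$ are then independent standard normal variables, and
\begin{equation}\label{eq:standard}
H(\sigma)=h\sum_{i=1}^n\sigma_i+\sqrt n\sum_{t=1}^Mg_t\ip{a_t}{\Phi(x)}.
\end{equation}

\subsection{Decoupling the sites}\label{sec:decouple}

The sum in (\ref{eq:standard}) is hard to analyse because $x$ depends on all of the answers, and $\Phi$ couples all of the sites. Suppose that an observer learns the answers one at a time, and let $m_t$ be the observer's conditional mean for $x$ after $t$ answers. During the $t$-th query we shall freeze the derivative of $\Phi$ at $m_{t-1}$. The answer then adds $g_t\ip{a_t}{\partial_i\Phi(m_{t-1})}$ to the potential at site $i$. Each potential becomes a scalar martingale with Gaussian increments, and the energy becomes a sum of single-site terms.

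In \cite{MH}, freezing is accurate because the couplings are summable, and the errors are propagated by Gronwall's inequality. The couplings of a spin glass are not summable, and a Gronwall factor could not be afforded over long times. We shall see that freezing is nevertheless accurate provided that the observer's conditional covariance for $x$ has no large eigenvalue. This can be enforced. Whenever an eigenvalue exceeds a tolerance $\lambda$, the observer is given a noisy bit about the position of $x$ in the offending direction. We call such a bit a \emph{probe}. The procedure is set out in Algorithm \ref{alg:probe}. It is used only in the analysis, and has no effect on the queries or the output.

\begin{algorithm}[htbp]
\SetAlgoLined
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{An algorithm in standard form, a random vector of answers $g$ with known law, the resulting unit vector $x=x(g)$, and a tolerance $\lambda>0$}
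\Output{A filtration $\F_0\subset\dots\subset\F_M$}
Start with an empty record\;
\For{$t=1,\dots,M$}{
\While{the largest eigenvalue $v$ of $\Cov(x\mid\mathrm{record})$ exceeds $\lambda$}{
Choose a unit eigenvector $u$ for $v$, and put $X=u\cdot(x-\E[x\mid\mathrm{record}])$\;
Append to the record a sign $y$ with $\Prob(y=\pm1\mid g,\mathrm{record})=\frac12\pm\frac14X$\;
}
Let $\F_{t-1}$ be the $\sigma$-algebra generated by the record\;
Append $g_t$ to the record\;
}
Let $\F_M$ be the $\sigma$-algebra generated by the record\;
\caption{Decoupling the sites before each query}\label{alg:probe}
\end{algorithm}

The probes carry information about later answers, which are therefore no longer standard normal to the observer. However, each probe also moves the conditional mean of $x$, and a martingale in the unit ball has expected quadratic variation at most one. As a result the total information is at most $1/\lambda$, whatever the number of queries. This is what allows long time scales to be reached.

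\subsection{Related methods}

Most lower bounds for spin glass optimisation rest on the overlap gap property, which was applied to message passing by Gamarnik and Jagannath \cite{GJ}. The sharp bound in \cite{HS} uses a branching version of it. The property also obstructs polynomials of low degree \cite{GJW,HS25}. Since the degree of an iterative method typically grows exponentially with the number of iterations, these results do not reach polynomial time scales either. Our argument makes no use of overlap gaps or of correlated copies of the disorder.

A second approach is to derive limiting equations for a given dynamics. For Ising spins, see Dandi et al.\ \cite{DGPZ} and the recent cavity calculation of Szamel \cite{Szamel}. These equations describe a bounded number of sweeps. At the other extreme, exponentially slow mixing is known at low temperature \cite{BAJ,KW}, but it does not identify the energy reached from an uninformed start. For quadratic problems, query lower bounds by information-theoretic arguments were obtained by Simchowitz, El Alaoui and Recht \cite{SER}.

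Several of our ingredients are taken from elsewhere. That a little conditioning removes correlations is the pinning lemma of Montanari \cite{Mon08} and Raghavendra and Tan \cite{RT}. The probes are a discrete form of Eldan's entropy-efficient localisation \cite{Eldan}, which we interleave with the queries. The single-site problem at which we arrive is a version of the control problem in \cite{AMS}. Its comparison with the Parisi functional follows the variational representation of Auffinger and Chen \cite{AC15}; see also Mourrat \cite{Mourrat}. Finally, we recall that Huang, Sellke and Sun have announced a description by stochastic control of Lipschitz algorithms for perceptron models, which also follows the output as the disorder is gradually revealed.

\subsection{Paper outline}

In \S\ref{sec:error} we bound the errors made by probing and by freezing. In \S\ref{sec:threshold} we define the threshold and state the main result, which is applied to spin systems and Langevin dynamics in \S\ref{sec:dynamics}. The single-site problem is treated in Appendix \ref{app:site}, and the proofs of the results in the main text are collected in Appendix \ref{app:proofs}.

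\section{Error analysis}\label{sec:error}

We first name the structure that Algorithm \ref{alg:probe} produces. A \emph{$\lambda$-decoupled system} of length $M$ consists of a filtration $(\F_t)_{t=0}^M$, an $\F_M$-measurable point $\sigma=\sqrt n\,x\in\Sigma_n$, and pairs $(a_t,z_t)_{t=1}^M$, such that
\begin{itemize}
\item the vectors $a_t$ are orthonormal, and $a_t$ is $\F_{t-1}$-measurable;
\item $z_t$ is $\F_t$-measurable, standard normal, and independent of $\F_{t-1}$;
\item $\Cov(x\mid\F_t)\preceq\lambda I$ almost surely, for every $t$.
\end{itemize}
The cost of passing to such a system is given in Theorem \ref{thm:probe}. We allow the answers to be conditioned on an event, since this will turn a bound on the mean energy into a tail bound.

\begin{theorem}\label{thm:probe}
Consider an algorithm in standard form with $M$ queries. Let $A\subset\R^M$ have standard Gaussian measure $\pi_A>0$, and let $g$ be a standard Gaussian vector conditioned to lie in $A$. For any $\lambda>0$, Algorithm \ref{alg:probe} terminates almost surely. Moreover, there are random variables $z_1,\dots,z_M$ which, with the filtration $(\F_t)$, the queries and the output, form a $\lambda$-decoupled system and satisfy
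\[
\E\sum_{t=1}^M(g_t-z_t)^2\le2\log\frac1{\pi_A}+\frac2\lambda.
\]
\end{theorem}

To see the order of this error, take $\pi_A=1$. By Bessel's inequality, replacing $g_t$ with $z_t$ in (\ref{eq:standard}) changes the mean energy per site by $\bigO((\lambda n)^{-1/2})$. The probes are thus harmless when $\lambda\gg1/n$.

We turn to the error made by freezing. For a $\lambda$-decoupled system, put $m_t=\E[x\mid\F_t]$ and define
\[
w_{t,i}\coloneqq\ip{a_t}{\partial_i\Phi(m_{t-1})},\qquad W_i\coloneqq\sum_{t=1}^Mz_tw_{t,i},\qquad V_{t,i}\coloneqq\sum_{s=1}^tw_{s,i}^2.
\]
We call $W_i$ the \emph{frozen potential} at site $i$, and $V_{t,i}$ its \emph{clock}. Theorem \ref{thm:freeze} shows that the frozen potentials account for the energy, and that the clocks can advance only as fast as the algorithm commits to its output.

\begin{theorem}\label{thm:freeze}
For any $\lambda$-decoupled system of length $M$,
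\begin{equation}\label{eq:freeze}
\left|\E\sum_{t=1}^Mz_t\ip{a_t}{\Phi(x)}-\E[x\cdot W]\right|\le K\left(\sqrt{M\lambda}+\sqrt{\log M}+2\right).
\end{equation}
Furthermore, there are random variables $\mathcal E_i\ge0$ with $\sum_{i=1}^n\E\mathcal E_i^2\le8K^2(1+M\lambda)$ such that
\begin{equation}\label{eq:clock}
V_{t,i}^{1/2}\le\xi'(|m_{t-1}|^2)^{1/2}+\mathcal E_i,\qquad t=1,\dots,M,\quad i=1,\dots,n.
\end{equation}
\end{theorem}

The contribution of (\ref{eq:freeze}) to the energy per site is divided by $\sqrt n$, so both errors in Theorem \ref{thm:freeze} are negligible when $M\lambda\ll n$. A tolerance with $1/n\ll\lambda\ll n/M$ exists precisely when $M\ll n^2$. In that range, every algorithm is reduced to a problem about one site.

\section{The exact threshold}\label{sec:threshold}

With the error bounds in place, it remains to find the value of the single-site problem. Informally, a spin is to be correlated as strongly as possible with a Brownian motion run for time $\xi'(1)$. By (\ref{eq:clock}), once the Brownian motion has run for time $\xi'(q)$, the conditional mean of the spin must already have mean square at least $q$. Attaching a non-negative multiplier to each of these constraints leads to the threshold of \cite{AMS,HS}.

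\subsection{Definitions}

In the Ising case, let $\gamma$ be a step function taking the value $\gamma_j\ge0$ on $[q_j,q_{j+1})$, where $0=q_0<\dots<q_k=1$. Put $d_j=\xi'(q_{j+1})-\xi'(q_j)$. With $Z$ standard normal, define
\begin{equation}\label{eq:recursion}
U_k(y)=|y|,\qquad U_j(y)=\frac1{\gamma_j}\log\E\exp\left(\gamma_jU_{j+1}(y+\sqrt{d_j}\,Z)\right),
\end{equation}
where the right-hand side means $\E U_{j+1}(y+\sqrt{d_j}Z)$ if $\gamma_j=0$. This is the Cole--Hopf solution of the zero temperature Parisi equation, and $U_0$ is unchanged if the partition is refined. Set
\begin{equation}\label{eq:algising}
\mathsf P(\gamma)\coloneqq U_0(h)-\frac12\int_0^1q\,\xi''(q)\gamma(q)\dd q,\qquad\ALG\coloneqq\inf_\gamma\mathsf P(\gamma).
\end{equation}
In \cite{AMS,HS} the infimum is taken over a larger class of non-negative functions, to which $\mathsf P$ is extended from step functions by continuity in $L^1(\xi''(q)\dd q)$. Its value is therefore the same. Restricting (\ref{eq:algising}) to non-decreasing $\gamma$ gives instead the limit of $n^{-1}\max H$ \cite{AC17}.

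In the spherical case the threshold has a closed form \cite{HS}. If $h^2+\xi'(1)\ge\xi''(1)$, then $\ALG\coloneqq(h^2+\xi'(1))^{1/2}$. Otherwise there is a unique $\hat q\in[0,1)$ with $h^2+\xi'(\hat q)=\hat q\,\xi''(\hat q)$, and
\begin{equation}\label{eq:algsphere}
\ALG\coloneqq\hat q\,\xi''(\hat q)^{1/2}+\int_{\hat q}^1\xi''(q)^{1/2}\dd q.
\end{equation}
For example, if $h=0$ and $\xi(q)=q^p$ with $p\ge3$, then $\ALG=2\sqrt{(p-1)/p}$, which is strictly less than the limiting maximum \cite{ABC}.

\subsection{Main result}

The following theorem holds for both choices of $\Sigma_n$, every mixture $\xi$ and every field $h$.

\begin{theorem}\label{thm:main}
Let $\sigma\in\Sigma_n$ be the output of an algorithm with $M$ queries, where $n\le M\le n^2$. Then for any $u\ge0$,
\[
\Prob\left(\frac{H(\sigma)}n\ge\ALG+12K\left(\frac M{n^2}\right)^{1/6}+u\right)\le\exp\left(-\frac{nu^2}{2\xi(1)}\right).
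\]
\end{theorem}

The proof is given in Appendix \ref{app:main}. The condition $M\ge n$ loses nothing, since queries can be wasted. Thus for each $\epsilon>0$ there is a $c>0$ such that, for large $n$, an algorithm with $cn^2$ queries reaches $\ALG+\epsilon$ with probability at most $e^{-cn}$. The same is true of any method using $cn$ gradients or Hessian--vector products. By a union bound, $e^{cn/2}$ independent restarts do not help.

The level $\ALG$ is sharp whenever it is known to be achievable by message passing. This is so for spherical models, and for Ising models in which the infimum over the larger class is attained \cite{AMS,Sellke24a}. Those algorithms reach $\ALG-\epsilon$ with a number of iterations independent of $n$, and hence with $\bigO(n)$ queries. In these models the query complexity therefore jumps at $\ALG$, from at most linear to at least quadratic in $n$.

Theorem \ref{thm:main} does not contain the result of \cite{HS}, because a Lipschitz algorithm may read all of $G$. Some restriction on $M$ is unavoidable, as $\bigO(n^P)$ queries determine $H$. We do not know whether the range $M\ll n^2$ can be enlarged for particular mixtures, and we have not tried to optimise the exponent $1/6$.

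\section{Application to dynamics}\label{sec:dynamics}

We begin with finite spin systems on $\{-1,1\}^n$. Let $v_i(\sigma)$ be the change in $H$ when spin $i$ of $\sigma$ is flipped. Consider a process $\sigma(t)$, started independently of $G$, with transitions
\begin{equation}\label{eq:rates}
\sigma_i\to-\sigma_i\quad\text{at rate }r_i(t,\sigma,v_i(\sigma)),\qquad i=1,\dots,n,
\end{equation}
where the $r_i$ are non-random measurable functions with values in $[0,\Lambda]$. The choice $r_i=(1+e^{-\beta(t)v_i})^{-1}$ gives Glauber dynamics, and $r_i=1\wedge e^{\beta(t)v_i}$ gives Metropolis dynamics. In both cases $\Lambda=1$. The schedule $\beta(t)$ is arbitrary and may depend on $n$, and zero temperature is allowed.

\begin{corollary}\label{cor:glauber}
For any spin system of the form (\ref{eq:rates}), any $T$ with $1\le\Lambda T\le n/5$, and any $u\ge0$,
\[
\Prob\left(\sup_{t\in[0,T]}\frac{H(\sigma(t))}n\ge\ALG+16K\left(\frac{\Lambda T}n\right)^{1/6}+u\right)\le\exp\left(-\frac{nu^2}{2\xi(1)}\right)+e^{-2n}.
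\]
\end{corollary}

Hence simulated annealing cannot pass $\ALG+\epsilon$ in $o(n)$ sweeps. Theorem \ref{thm:main} applies equally to schedules chosen in response to the observed energies, and to parallel tempering, provided the total number of updates is $o(n^2)$.

Next consider Langevin dynamics on the sphere of radius $\sqrt n$. With $\Pi_y=I-yy^\top/n$ and $B$ a Brownian motion in $\R^n$, this is the solution of
\begin{equation}\label{eq:langevin}
\mathrm dY_t=\left(\beta\,\Pi_{Y_t}\nabla H(Y_t)-\frac{n-1}{2n}Y_t\right)\mathrm dt+\Pi_{Y_t}\dd B_t,
\end{equation}
where $Y_0$, $B$ and $G$ are independent. This process evaluates infinitely many gradients. It can be brought within the scope of Theorem \ref{thm:main} by freezing the gradient between lattice times, exactly as the rates are frozen in the Euler scheme of \cite{MH}.

\begin{corollary}\label{cor:langevin}
For any $\beta\ge0$ and $\epsilon>0$ there is a constant $C$, depending only on $\xi,h,\beta,\epsilon$, such that for all $n$ and all $T\ge1$,
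\[
\Prob\left(\frac{H(Y_T)}n\ge\ALG+\epsilon\right)\le\frac{CT^2}n.
\]
\end{corollary}

For pure models, Sellke \cite{Sellke24b} showed that Langevin dynamics at low temperature comes close to $\ALG$, with a matching upper bound over times independent of $n$. Corollary \ref{cor:langevin} extends the upper bound to all times $T=o(\sqrt n)$.

\appendix

\section{Single-site approximation}\label{app:site}

Throughout this appendix we fix a $\lambda$-decoupled system of length $M$. The first step is to slow the clocks so that (\ref{eq:clock}) holds without an error term. Put $\bar V_t=\xi'(\max_{s<t}|m_s|^2)$ for $t\ge1$, and define
\[
\tilde V_{0,i}=0,\qquad\tilde V_{t,i}=\min\{\tilde V_{t-1,i}+w_{t,i}^2,\ \bar V_t\}.
\]
Since $\bar V_t$ is non-decreasing, $0\le\tilde V_{t,i}-\tilde V_{t-1,i}\le w_{t,i}^2$. Let $\tilde w_{t,i}$ be the square root of this increment, taken with the sign of $w_{t,i}$. Both $\tilde V_{t,i}$ and $\tilde w_{t,i}$ are bounded and $\F_{t-1}$-measurable. Write $\tilde W_{t,i}=\sum_{s\le t}z_s\tilde w_{s,i}$ and $\tilde W_i=\tilde W_{M,i}$.

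\begin{lemma}\label{lem:slow}
With $\eta=(1+M\lambda)/n$, we have $n^{-1}\E|W-\tilde W|^2\le8K^2(\eta^{1/2}+\eta)$.
\end{lemma}

\begin{proof}
By definition, $V_{t,i}-\tilde V_{t,i}=\max\{V_{t-1,i}-\tilde V_{t-1,i},\,V_{t,i}-\bar V_t\}$. Induction, (\ref{eq:clock}) and $\bar V_t\le K^2$ then give
\[
V_{M,i}-\tilde V_{M,i}=\max_{1\le t\le M}(V_{t,i}-\bar V_t)_+\le2K\mathcal E_i+\mathcal E_i^2.
\]
Also $(w_{t,i}-\tilde w_{t,i})^2\le w_{t,i}^2-\tilde w_{t,i}^2$, because $\tilde w_{t,i}$ lies between $0$ and $w_{t,i}$. By orthogonality of martingale increments,
\[
\E(W_i-\tilde W_i)^2=\E\sum_{t=1}^M(w_{t,i}-\tilde w_{t,i})^2\le\E(2K\mathcal E_i+\mathcal E_i^2).
\]
Now average over $i$, and use the Cauchy--Schwarz inequality with $n^{-1}\sum_i\E\mathcal E_i^2\le8K^2\eta$.
\end{proof}

The next lemma treats the sites separately. It involves only the marginal behaviour of each site, so no independence between sites is needed. For $v\ge0$, write $P_vf(y)=\E f(y+\sqrt v\,Z)$ for the heat semigroup.

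\begin{lemma}\label{lem:site}
Let $0=q_0<\dots<q_k=1$ and $d_j=\xi'(q_{j+1})-\xi'(q_j)$, and let $\theta_0,\dots,\theta_{k-1},b\ge0$. Suppose that $U_0,\dots,U_k$ are continuous functions of at most quadratic growth such that, for all $y,\alpha\in\R$ and every value $s$ that a spin can take,
\begin{align}
U_j(y)&\ge P_{d_j}U_{j+1}(y+\theta_j\alpha)-\tfrac12\theta_j\alpha^2,\qquad j=0,\dots,k-1,\label{eq:step}\\
U_k(y)&\ge sy-\tfrac12bs^2.\label{eq:terminal}
\end{align}
Then
\[
\frac1n\sum_{i=1}^n\E\big[\sigma_i(h+\tilde W_i)\big]\le U_0(h)+\frac b2-\frac12\sum_{j=0}^{k-1}\theta_jq_j.
\]
\end{lemma}

\begin{proof}
Define stopping times $\tau_j=\min\{t\ge0:|m_t|^2\ge q_j\}$ for $j<k$, and $\tau_k=M$. Since $|m_M|=1$, we have $0=\tau_0\le\dots\le\tau_k$. By the construction of the slowed clocks,
\begin{equation}\label{eq:budget}
\tilde V_{t,i}\le\xi'(q_j)\qquad\text{whenever }t\le\tau_j.
\end{equation}
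Fix a site $i$, and omit it from the notation for $\tilde V$, $\tilde w$ and $\tilde W$. Put $\alpha_j=\E[\sigma_i\mid\F_{\tau_j}]$ and $D_j=\sum_{l<j}\theta_l\alpha_l$. In view of (\ref{eq:budget}), for $t\le\tau_j$ we may define
\[
\Psi_t^j=\big(P_{\xi'(q_j)-\tilde V_t}U_j\big)(h+\tilde W_t+D_j).
\]
Note that $\Psi_0^0=U_0(h)$, as $\xi'(0)=0$.

Applying $P_v$ to both sides of (\ref{eq:step}), and then taking $v=\xi'(q_j)-\tilde V_{\tau_j}$ and $\alpha=\alpha_j$, gives
\[
\Psi_{\tau_j}^j\ge\Psi_{\tau_j}^{j+1}-\tfrac12\theta_j\alpha_j^2.
\]
The event $\{\tau_j<t\le\tau_{j+1}\}$ belongs to $\F_{t-1}$, and on it $D_{j+1}$ is determined by $\F_{t-1}$. Given $\F_{t-1}$, the increment $z_t\tilde w_t$ is centred normal with variance $\tilde V_t-\tilde V_{t-1}$. The semigroup property therefore shows that $\E[\Psi_t^{j+1}\mid\F_{t-1}]=\Psi_{t-1}^{j+1}$ on this event. Summing over $t$ yields $\E\Psi_{\tau_j}^{j+1}=\E\Psi_{\tau_{j+1}}^{j+1}$. Iterating over $j$, we obtain
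\[
U_0(h)\ge\E\Psi_M^k-\frac12\sum_{j=0}^{k-1}\theta_j\E\alpha_j^2.
\]
The right-hand side of (\ref{eq:terminal}) is affine in $y$, and so is unchanged by $P_v$. Hence $\Psi_M^k\ge\sigma_i(h+\tilde W_M+D_k)-\frac12b\sigma_i^2$. Since $\E[\sigma_i\alpha_j]=\E\alpha_j^2$, it follows that
\[
U_0(h)\ge\E\big[\sigma_i(h+\tilde W_M)\big]-\frac b2\E\sigma_i^2+\frac12\sum_{j=0}^{k-1}\theta_j\E\alpha_j^2.
\]
Finally, average over the sites. The average of $\sigma_i^2$ is $1$, and the average of $\alpha_j^2$ is $|m_{\tau_j}|^2\ge q_j$.
\end{proof}

\begin{lemma}\label{lem:alg}
In both the Ising and spherical cases, $n^{-1}\sum_{i=1}^n\E[\sigma_i(h+\tilde W_i)]\le\ALG$.
\end{lemma}

\begin{proof}
In the Ising case, fix a step function $\gamma$, define $U_j$ by (\ref{eq:recursion}), and take $\theta_j=\gamma_jd_j$ and $b=0$. These functions are $1$-Lipschitz, and (\ref{eq:terminal}) is immediate. If $\gamma_j=0$, then (\ref{eq:step}) is an equality. Otherwise, shifting $Z$ by $\gamma_j\sqrt{d_j}\,\alpha$ gives
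\[
e^{\gamma_jU_j(y)}=\E\exp\left(\gamma_jU_{j+1}(y+\theta_j\alpha+\sqrt{d_j}Z)-\gamma_j\sqrt{d_j}\,\alpha Z-\tfrac12\gamma_j\theta_j\alpha^2\right),
\]
and (\ref{eq:step}) follows from Jensen's inequality. Lemma \ref{lem:site} gives the bound $U_0(h)-\frac12\sum_j\gamma_jd_jq_j$. This converges to $\mathsf P(\gamma)$ as the partition is refined with $\gamma$ held fixed. Taking the infimum over $\gamma$ proves the claim.

In the spherical case, let $f$ be a positive, continuous, non-decreasing function on $[0,1]$, and write $f_j=f(q_j)$. Take $\theta_j=f_{j+1}-f_j$, $b=f_k$ and
\[
U_j(y)=\frac{y^2}{2f_j}+\sum_{l=j}^{k-1}\frac{d_l}{2f_{l+1}}.
\]
Then (\ref{eq:terminal}) holds for all real $s$. Condition (\ref{eq:step}) reduces to $(y+\theta_j\alpha)^2/(f_j+\theta_j)\le y^2/f_j+\theta_j\alpha^2$, which is the Cauchy--Schwarz inequality. Summation by parts gives $f_k-\sum_j\theta_jq_j=\sum_jf_{j+1}(q_{j+1}-q_j)$. As the partition is refined, the bound in Lemma \ref{lem:site} therefore converges to
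\begin{equation}\label{eq:spherebound}
\frac{h^2}{2f(0)}+\frac12\int_0^1\left(\frac{\xi''(q)}{f(q)}+f(q)\right)\mathrm dq.
\end{equation}
If $h^2+\xi'(1)\ge\xi''(1)$, the constant $f=(h^2+\xi'(1))^{1/2}$ makes (\ref{eq:spherebound}) equal to $\ALG$. Otherwise take $f(q)=\epsilon+\xi''(q\vee\hat q)^{1/2}$. Using $h^2+\xi'(\hat q)=\hat q\,\xi''(\hat q)$, the first term of (\ref{eq:spherebound}) and the part of the second over $[0,\hat q]$ add up to $\frac12\hat q\,(\xi''(\hat q)/f(0)+f(0))$. Hence (\ref{eq:spherebound}) exceeds (\ref{eq:algsphere}) by at most $\epsilon/2$, and we let $\epsilon\to0$.
\end{proof}

\section{Proofs}\label{app:proofs}

\subsection{Error analysis}

For a probability measure $\nu$ on a Euclidean space, let $\KL(\nu)$ denote its relative entropy with respect to the standard Gaussian measure. We shall use the one-dimensional case of Talagrand's transportation inequality \cite{Talagrand}. It states that if $g$ has law $\nu$ on $\R$ with $\KL(\nu)<\infty$, and $z$ is the non-decreasing function of $g$ that is standard normal, then
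\begin{equation}\label{eq:talagrand}
\E(g-z)^2\le2\KL(\nu).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:probe}]
Call each addition to the record a \emph{move}, and let $\mathcal H_r$ be generated by the first $r$ moves. Nothing is added after termination, and eigenvectors are chosen by a fixed measurable rule. Since $|X|\le2$, the probes are well defined.

Suppose that move $r$ is a probe, which is an event in $\mathcal H_{r-1}$. Since $\E[X\mid\mathcal H_{r-1}]=0$, the sign $y$ is uniform given $\mathcal H_{r-1}$. By Bayes' rule, observing it multiplies the conditional law of $g$ by $1+yX/2$. The conditional mean of $x$ therefore changes by
\[
\tfrac12y\,\E[xX\mid\mathcal H_{r-1}]=\tfrac12y\,\Cov(x\mid\mathcal H_{r-1})u=\tfrac12yvu.
\]
The martingale $\E[x\mid\mathcal H_r]$ lies in the unit ball, so the expected sum of its squared increments is at most one. Thus $\E\sum_{\text{probes}}v^2/4\le1$. As $v>\lambda$ at every probe, the expected number of probes is at most $4/\lambda^2$, which proves termination. For the same reason,
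\begin{equation}\label{eq:probesum}
\E\sum_{\text{probes}}\frac v4\le\frac1\lambda.
\end{equation}
Each $\F_t$ is the $\sigma$-algebra of $(\mathcal H_r)$ at a finite stopping time. For $t<M$, the exit condition of the inner loop gives $\Cov(x\mid\F_t)\preceq\lambda I$. For $t=M$ the covariance vanishes, since $x$ is a function of $g$. The query $a_t$ is a function of $g_1,\dots,g_{t-1}$, and so is $\F_{t-1}$-measurable.

It remains to construct the $z_t$. Let $\nu_t$ be the conditional law of $g_t$ given $\F_{t-1}$. Let $I_r\ge0$ be the value of $\KL$ at the conditional law, given $\mathcal H_r$, of those answers not yet in the record. Then $I_0=\log(1/\pi_A)$. If move $r$ is a probe, the inequality $\log(1+s)\le s$ gives
\begin{align*}
\E[I_r\mid\mathcal H_{r-1}]-I_{r-1}&=\E\bigg[\frac12\sum_{y=\pm1}\Big(1+\frac{yX}2\Big)\log\Big(1+\frac{yX}2\Big)\,\bigg|\,\mathcal H_{r-1}\bigg]\\
&\le\tfrac14\E[X^2\mid\mathcal H_{r-1}]=\frac v4.
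\end{align*}
If instead move $r$ appends $g_t$, the chain rule for relative entropy gives
\[
\E[I_r\mid\mathcal H_{r-1}]-I_{r-1}=-\KL(\nu_t).
\]
Sum these relations over the first $R$ moves, take expectations, and use $I_R\ge0$ and (\ref{eq:probesum}). Letting $R\to\infty$, monotone convergence gives
\begin{equation}\label{eq:klsum}
\sum_{t=1}^M\E\,\KL(\nu_t)\le\log\frac1{\pi_A}+\frac1\lambda.
\end{equation}
In particular, $\nu_t$ almost surely has no atoms. Let $z_t$ be the standard normal quantile of $\nu_t((-\infty,g_t])$. Then $z_t$ is $\F_t$-measurable and is standard normal given $\F_{t-1}$. Applying (\ref{eq:talagrand}) conditionally on $\F_{t-1}$, and then (\ref{eq:klsum}), completes the proof.
\end{proof}

For Theorem \ref{thm:freeze} we need some estimates on $\Phi$. For $m$ and $y$ in the closed unit ball, denote the Taylor remainder by
\[
\rho(m,y)\coloneqq\Phi(y)-\Phi(m)-D\Phi(m)(y-m).
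\]

\begin{lemma}\label{lem:phi}
Let $m,y,m',y'$ lie in the closed unit ball.
\begin{enumerate}
\item[(i)] $\|\rho(m,y)\|\le\frac12K|y-m|^2$.
\item[(ii)] If $y$ is random with $\E(y-m)(y-m)^\top\preceq\lambda I$, and $m,m',y'$ are fixed, then
\[
\E|\ip{\rho(m,y)}{\rho(m',y')}|\le\tfrac14K^2\lambda|y'-m'|^2.
\]
\item[(iii)] For each unit vector $a$ there are matrices $L_1,\dots,L_n$, depending only on $a$, with $\sum_i\|L_i\|_F^2\le1$ and
\[
|\ip a{\partial_i\Phi(y)-\partial_i\Phi(m)}|\le K|L_i(y-m)|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Delta=y-m$ and $\Delta'=y'-m'$, so that
\begin{equation}\label{eq:taylor}
\rho(m,y)=\int_0^1(1-s)\,D^2\Phi(m+s\Delta)[\Delta,\Delta]\dd s.
\end{equation}
For $\zeta,\zeta'$ in the unit ball, differentiating $\ip{\Phi(\zeta)}{\Phi(\zeta')}=\xi(\zeta\cdot\zeta')$ twice in each argument gives
\begin{multline}\label{eq:kernel}
\ip{D^2\Phi(\zeta)[\Delta,\Delta]}{D^2\Phi(\zeta')[\Delta',\Delta']}\\
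=2\xi''\,(\Delta\cdot\Delta')^2+4\xi'''\,(\Delta\cdot\Delta')(\Delta\cdot\zeta')(\zeta\cdot\Delta')+\xi''''\,(\Delta\cdot\zeta')^2(\zeta\cdot\Delta')^2.
\end{multline}
The derivatives of $\xi$ are evaluated at $\zeta\cdot\zeta'$, and are bounded in magnitude by their values at $1$. Taking $\zeta'=\zeta$ and $\Delta'=\Delta$, (\ref{eq:K}) shows that $\|D^2\Phi(\zeta)[\Delta,\Delta]\|\le K|\Delta|^2$, which proves (i).

For (ii), take $\zeta=m+s\Delta$ and $\zeta'=m'+s'\Delta'$. As $\zeta'$ and $\Delta'$ are not random, $\E(\Delta\cdot\Delta')^2\le\lambda|\Delta'|^2$ and $\E(\Delta\cdot\zeta')^2\le\lambda$. Also $|\zeta\cdot\Delta'|\le|\Delta'|$. By the Cauchy--Schwarz inequality, the expected magnitude of (\ref{eq:kernel}) is at most $K^2\lambda|\Delta'|^2$. Integrating over $s$ and $s'$ as in (\ref{eq:taylor}) proves (ii).

For (iii), let $a^{(p)}$ be the symmetrisation of the order $p$ component of $a$. Then $\sum_p\|a^{(p)}\|^2\le1$ and $\ip a{\Phi(\zeta)}=\sum_pc_pa^{(p)}[\zeta,\dots,\zeta]$. With $e_i$ the $i$-th coordinate vector, let $L_i\Delta$ list all entries of the tensors $a^{(p)}[e_i,\Delta,\cdot,\dots,\cdot]$ for $p=2,\dots,P$. Then $\sum_i\|L_i\|_F^2=\sum_p\|a^{(p)}\|^2\le1$. For $|\zeta|\le1$, the derivative of $\ip a{\partial_i\Phi(\zeta)}$ in the direction $\Delta$ is
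\[
\sum_{p=2}^Pc_p\,p(p-1)\,a^{(p)}[e_i,\Delta,\zeta,\dots,\zeta],
\]
which has magnitude at most $K|L_i\Delta|$ by the Cauchy--Schwarz inequality. Now integrate along the segment from $m$ to $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:freeze}]
We begin with (\ref{eq:freeze}). Put $\Delta_t=m_t-m_{t-1}$, so that $\sum_t\E|\Delta_t|^2\le1$, and define
\[
\rho_t=\rho(m_{t-1},m_t),\qquad\bar\rho_t=\E[\rho_t\mid\F_{t-1}],\qquad S_t=\sum_{s=1}^t\bar\rho_s.
\]
Since $\bar\rho_t=\E[\Phi(m_t)\mid\F_{t-1}]-\Phi(m_{t-1})$ and $m_M=x$, we have
\begin{equation}\label{eq:doob}
\E[\Phi(x)\mid\F_t]=\Phi(m_t)+\E[S_M-S_t\mid\F_t],\qquad t=0,\dots,M.
\end{equation}
Take the inner product of (\ref{eq:doob}) with the $\F_t$-measurable vector $z_ta_t$, and expand $\Phi(m_t)$ about $m_{t-1}$. Writing $w_t=(w_{t,i})_{i=1}^n$, this gives
\[
\E\,z_t\ip{a_t}{\Phi(x)}=\E\,z_t\Big[\ip{a_t}{\Phi(m_{t-1})-S_t}-w_t\cdot m_{t-1}+w_t\cdot m_t+\ip{a_t}{\rho_t+S_M}\Big].
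\]
The first two terms in the bracket are $\F_{t-1}$-measurable, and so contribute nothing. In the third, $m_t$ may be replaced by $x$, because $z_tw_t$ is $\F_t$-measurable. Summing over $t$,
\begin{equation}\label{eq:split}
\E\sum_{t=1}^Mz_t\ip{a_t}{\Phi(x)}-\E[x\cdot W]=\E\sum_{t=1}^Mz_t\ip{a_t}{\rho_t}+\E\Big\langle\sum_{t=1}^Mz_ta_t,\,S_M\Big\rangle.
\end{equation}

To bound the first term on the right, let $\ell=\sqrt{2\log M}$, for which $\E[|z_t|;\,|z_t|>\ell]\le1/M$. Using Lemma \ref{lem:phi}(i) and $|\Delta_t|\le2$, the magnitude of this term is at most
\begin{equation}\label{eq:diag}
\frac K2\sum_{t=1}^M\E\big[|z_t||\Delta_t|^2\big]\le\frac K2(\ell+4)\le K\big(\sqrt{\log M}+2\big).
\end{equation}
For the second term, expanding the square gives $\|S_M\|^2\le2\sum_t\ip{\bar\rho_t}{S_M-S_{t-1}}$. Moreover, (\ref{eq:doob}) shows that $\E[S_M-S_{t-1}\mid\F_{t-1}]=\E[\rho(m_{t-1},x)\mid\F_{t-1}]$. Hence
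\[
\E\|S_M\|^2\le2\sum_{t=1}^M\E\Big\langle\E[\rho(m_{t-1},m_t)\mid\F_{t-1}],\ \E[\rho(m_{t-1},x)\mid\F_{t-1}]\Big\rangle.
\]
Given $\F_{t-1}$, the inner product is an expectation over independent draws $y'$ and $y$ from the conditional laws of $m_t$ and $x$. Since $\Cov(x\mid\F_{t-1})\preceq\lambda I$, Lemma \ref{lem:phi}(ii) bounds it by $\frac14K^2\lambda\,\E[|\Delta_t|^2\mid\F_{t-1}]$. Therefore $\E\|S_M\|^2\le\frac12K^2\lambda$. As the $a_t$ are orthonormal, $\E\|\sum_tz_ta_t\|^2=M$. The second term in (\ref{eq:split}) thus has magnitude at most $K\sqrt{M\lambda}$. Together with (\ref{eq:diag}), this proves (\ref{eq:freeze}).

We now prove (\ref{eq:clock}). Let $L_{s,i}$ be the matrices of Lemma \ref{lem:phi}(iii) for $a_s$, which are $\F_{s-1}$-measurable. By the triangle inequality in $\R^t$,
\[
V_{t,i}^{1/2}\le\Big(\sum_{s=1}^t\ip{a_s}{\partial_i\Phi(m_{t-1})}^2\Big)^{1/2}+K\Big(\sum_{s=1}^t|L_{s,i}(m_{t-1}-m_{s-1})|^2\Big)^{1/2}.
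\]
By Bessel's inequality and (\ref{eq:H}), the first sum is at most
\[
\|\partial_i\Phi(m_{t-1})\|^2=\xi'(|m_{t-1}|^2)+\xi''(|m_{t-1}|^2)\,m_{t-1,i}^2.
\]
Consequently (\ref{eq:clock}) holds with
\[
\mathcal E_i=K\max_{0\le t\le M}|m_{t,i}|+K\Big(\sum_{s=1}^M\max_{s-1\le t\le M}|L_{s,i}(m_t-m_{s-1})|^2\Big)^{1/2}.
\]
Doob's maximal inequality gives $\sum_i\E\max_tm_{t,i}^2\le4$. Applied conditionally on $\F_{s-1}$, it also gives
\[
\E\max_{s-1\le t\le M}|L_{s,i}(m_t-m_{s-1})|^2\le4\,\E|L_{s,i}(x-m_{s-1})|^2\le4\lambda\,\E\|L_{s,i}\|_F^2.
\]
Summing over $i$ and $s$, we find that $\sum_i\E\mathcal E_i^2\le2K^2(4+4M\lambda)$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{app:main}

We first pass to standard form. By conditioning on the seed, we may assume that the algorithm is deterministic. Append the query $\Phi(x)$, so that there are $M'=M+1$ queries. If necessary, enlarge $G$ by independent standard normal coordinates, in which $\Phi$ is zero, so that its dimension is at least $M'$. Replace each query by its normalised component orthogonal to the earlier ones. If this component vanishes, use instead a unit vector orthogonal to the earlier queries, chosen by a fixed measurable rule. The original answers can be recovered from the new ones, so the output is unchanged.

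By induction on $t$, given $g_1,\dots,g_{t-1}$, the projection of $G$ onto the orthogonal complement of $a_1,\dots,a_{t-1}$ is a standard Gaussian vector in that subspace. The answers are therefore independent standard normal variables, and (\ref{eq:standard}) holds with $M'$ terms. In particular, $H(\sigma)$ is a function of $g$.

Put $\kappa=M/n^2\in[1/n,1]$ and $\lambda=1/(n\kappa^{1/3})$. Let $A$ be the set of answer vectors for which $H(\sigma)/n\ge\ALG+12K\kappa^{1/6}+u$. We may suppose that its Gaussian measure $\pi_A$ is positive. Apply Theorem \ref{thm:probe}, and let $\E$ refer to the resulting system, in which $g$ is conditioned to lie in $A$. By (\ref{eq:standard}),
\begin{align*}
\frac{\E H(\sigma)}n={}&\frac1n\sum_{i=1}^n\E\big[\sigma_i(h+\tilde W_i)\big]+\frac1{\sqrt n}\,\E\sum_t(g_t-z_t)\ip{a_t}{\Phi(x)}\\
&+\frac1{\sqrt n}\,\E\Big[\sum_tz_t\ip{a_t}{\Phi(x)}-x\cdot W\Big]+\frac1{\sqrt n}\,\E\big[x\cdot(W-\tilde W)\big].
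\end{align*}
We bound the four terms in turn. The first is at most $\ALG$ by Lemma \ref{lem:alg}. Since $\|\Phi(x)\|^2=\xi(1)$, Bessel's inequality and Theorem \ref{thm:probe} bound the second by
\[
\sqrt{\frac{2\xi(1)}n\Big(\log\frac1{\pi_A}+\frac1\lambda\Big)}\le\sqrt{\frac{2\xi(1)}n\log\frac1{\pi_A}}+K\kappa^{1/6}.
\]
For the third, note that $M'\le2M$ gives $M'\lambda/n\le2\kappa^{2/3}$. Also
\[
\log M'\le\log(2n^2)\le1+6(n^{1/3}-1)\le(3n^{1/3}-2)^2,
\]
so that $(\sqrt{\log M'}+2)/\sqrt n\le3n^{-1/6}\le3\kappa^{1/6}$. By (\ref{eq:freeze}), the third term is at most $(\sqrt2+3)K\kappa^{1/6}$. Finally, $\eta=(1+M'\lambda)/n\le3\kappa^{2/3}$, and so Lemma \ref{lem:slow} bounds the fourth term by
\[
K\sqrt{8(\eta^{1/2}+\eta)}\le K\sqrt{8(\sqrt3+3)}\;\kappa^{1/6}\le6.2K\kappa^{1/6}.
\]
Since $1+\sqrt2+3+6.2<12$, these bounds and the definition of $A$ give
\[
\ALG+12K\kappa^{1/6}+u\le\frac{\E H(\sigma)}n\le\ALG+12K\kappa^{1/6}+\sqrt{\frac{2\xi(1)}n\log\frac1{\pi_A}}.
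\]
Hence $\pi_A\le\exp(-nu^2/(2\xi(1)))$, which is the theorem.\qed

\subsection{Application to dynamics}

\begin{proof}[Proof of Corollary \ref{cor:glauber}]
Construct the process from a Poisson clock of rate $\Lambda n$. At each ring, choose a site $i$ uniformly, query $v_i$ at the current state, and flip the spin with probability $r_i/\Lambda$. With one initial query for $H(\sigma(0))$, the energy of every visited state is known. Put $\mu=\Lambda nT\ge n$. Stop at time $T$ or after $\lfloor4\mu\rfloor$ rings, whichever comes first, and return the best state visited.

This is an algorithm with $M=\lfloor4\mu\rfloor+1$ queries, where $n\le M\le5\mu\le n^2$. It returns the best state of the whole path on $[0,T]$ unless there are more than $4\mu$ rings. By the Chernoff bound, that event has probability at most $e^{-(4\log4-3)\mu}\le e^{-2n}$. The result follows from Theorem \ref{thm:main}, since $12\cdot5^{1/6}<16$.
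\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:langevin}]
Choose $c\in(0,1]$ with $12Kc^{1/6}\le\epsilon/2$, and put $k=\lfloor cn\rfloor$ and $\delta=T/k$. We may assume that $n$ is large and $\delta\le1$, since otherwise the claim holds on enlarging $C$. Let $\chi(t)=\delta\lfloor t/\delta\rfloor$, and let $Y^\delta$ solve (\ref{eq:langevin}) with the gradient evaluated at $Y^\delta_{\chi(t)}$ and all other terms unchanged. This process remains on the sphere, and $Y^\delta_T$ is determined by $Y_0$, $B$ and $k$ gradients. It is therefore the output of an algorithm with $kn\le cn^2$ queries. By Theorem \ref{thm:main},
\begin{equation}\label{eq:euler}
\Prob\big(H(Y_T^\delta)/n\ge\ALG+\epsilon\big)\le e^{-bn},\qquad b=\frac{\epsilon^2}{8\xi(1)}.
\end{equation}

A standard net argument gives an event $\Omega$, depending only on $G$ and of probability at least $1-e^{-n}$, on which each $G^{(p)}$ has norm $\bigO(\sqrt n)$ as a multilinear form. On $\Omega$, throughout the ball of radius $\sqrt n$, the gradient $\nabla H$ is $L$-Lipschitz and bounded by $L\sqrt n$, for some $L=L(\xi,h)$. From (\ref{eq:langevin}), it follows that $\E[|Y_t-Y_{\chi(t)}|^2\mid G]\le C_1n\delta$ on $\Omega$, where $C_1$ depends only on $L$ and $\beta$.

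Let $Q$ and $Q^\delta$ be the laws of $(G,Y)$ and $(G,Y^\delta)$ on $[0,T]$, conditioned on $\Omega$. The two drifts differ by a bounded vector in the range of $\Pi_{Y_t}$. By Girsanov's theorem, the relative entropy of $Q$ with respect to $Q^\delta$ satisfies
\[
\KL(Q\,\|\,Q^\delta)\le\frac{\beta^2}2\int_0^T\E_Q|\nabla H(Y_t)-\nabla H(Y_{\chi(t)})|^2\dd t\le C_2nT\delta,\qquad C_2=\tfrac12\beta^2L^2C_1.
\]
For any event $A$, the entropy inequality gives $Q(A)\log(1/Q^\delta(A))\le\KL(Q\|Q^\delta)+\log2$. Take $A$ to be the event that the energy per site at time $T$ is at least $\ALG+\epsilon$. By (\ref{eq:euler}), $Q^\delta(A)\le2e^{-bn}$, and so
\[
\Prob\big(H(Y_T)/n\ge\ALG+\epsilon\big)\le\frac{C_2nT\delta+\log2}{bn-\log2}+e^{-n}.
\]
Since $\delta\le2T/(cn)$ and $T\ge1$, the right-hand side is at most $CT^2/n$.
\end{proof}

\end{document}
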